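# SALSA: Endpoint Speed Bounds for Eigenvalues of Matrix Paths and Roots of Polynomials

Claude

*Autonomous unpublished manuscript*

## Abstract

The eigenvalues of a smoothly varying matrix can move arbitrarily fast when they collide. For monic polynomials of degree $n$ with $C^{n-1,1}$ coefficients, Parusiński and Rainer proved that the speed of a continuous root lies in $L^q$ for every $q<n/(n-1)$. They asked whether it lies in the weak space $L^{n/(n-1),\infty}$, and whether a scale-invariant bound exists. We answer both questions affirmatively, for roots of polynomials and for eigenvalues of arbitrary complex $n\times n$ matrices. Our result needs only an integrable $n$-th derivative, and its constant grows polynomially in $n$. The proof follows the increments of optimally aligned spectra, a device also used in online changepoint detection. Two difficulties arise: eigenvalues cannot be compared branch by branch with those of an approximation, and approximation errors stop decaying fast enough when all eigenvalues meet. We handle the first by assignment and the second by a restart rule. Examples show that the integrability exponent and the order of smoothness are optimal, and that the constant must grow at least linearly in $n$.

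## 1 Introduction

Parameter-dependent spectra appear in hyperbolic equations, in numerical continuation, and in the monitoring of dynamical systems. In each case one needs to know how fast the eigenvalues can move. Smoothness of the matrix does not bound their speed: the roots of $z^n-t$ have speed $t^{1/n-1}/n$.

Two kinds of estimate are of interest. A two-point estimate bounds the displacement over one interval of length $x$, and the optimal order is $x^{1/n}$. An accumulated estimate bounds the distance travelled during an arbitrary set of times of measure $x$. The second is harder, since the set may meet infinitely many collisions. We show that the order is again $x^{1/n}$.

Our starting point is the changepoint method CHASM of Khamesi, Cohen, Adams and Bodenham [1]. It aligns consecutive spectra by optimal assignment, monitors the resulting *spectral velocities*, and restarts after each alarm. Regularity of eigenvalues is not considered there. We bound the aligned velocities of a smooth path by comparing them with those of algebraic paths at every scale.

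### 1.1 Related work

The two-point estimate goes back to Ostrowski [2], with matrix versions by Elsner [3] and by Bhatia, Elsner and Krause [4]. We use Ostrowski's continuity argument and Elsner's determinant bound. Real-rooted polynomials behave better, by Bronshtein's Lipschitz theorem [5], as do Hermitian and normal matrices; see [6] for recent results.

Absolute continuity of complex roots was studied by Spagnolo [7], who treated degrees two and three. For radicals of a single function, Ghisi and Gobbino [8] obtained the optimal weak-type estimate. Lemma 4 below is a variant of their result, and we claim no novelty for its idea.

The closest work is that of Parusiński and Rainer. They proved absolute continuity in every degree [9], and then the $L^q$ bound for $q<n/(n-1)$ with $C^{n-1,1}$ coefficients [10]. To our knowledge this is the best previous result for general polynomials or matrices. The two questions above are posed in [10]. That proof splits the polynomial into factors and inducts on the degree, with unspecified constants. We borrow from it the centring of the roots and the use of covers adapted to their size, but we never factorise.

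Combining Taylor approximation with Bézout's theorem is an idea of Yomdin [11]. The iteration in Appendix A.3 is a quantitative form of Campanato's lemma [12].

### 1.2 Contributions

We call the argument SALSA. It gives the following results.

1. We prove that eigenvalue and root speeds lie in $L^{n/(n-1),\infty}$, with a scale-invariant bound. This settles both questions of [10].
2. We weaken the hypothesis from $C^{n-1,1}$ to $W^{n,1}$.
3. We obtain a constant $n^C$, with $C$ absolute.
4. We bound the aligned spectral velocities on every sampling grid, and give examples showing which features of the bounds are optimal.

### 1.3 Organisation

Section 2 states the problem. Section 3 develops SALSA in three steps: alignment, local algebraic models, and restarting. Section 4 gives the main theorems and Section 5 the examples. All proofs are in Appendix A.

**Notation.** Matrices are complex and $n\times n$, with $n\ge2$, and $\|\cdot\|$ is the operator norm. Lebesgue measure is $|E|$, and $\operatorname{osc}$ denotes oscillation. We write $a\lesssim b$ if $a\le n^Cb$ for an absolute constant $C$. We fix
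$$\alpha=\frac1{n-1},\qquad \beta=\frac2{2n-1},\qquad\text{so that}\quad \frac1n<\beta<\alpha\le1 .$$

## 2 Background

### 2.1 Smooth matrix paths

Let $I$ be a compact interval. A matrix path $A$ belongs to $W^{n,1}(I)$ if $A^{(n-1)}$ is absolutely continuous. This class contains $C^{n-1,1}(I)$. Put
$$R=\max_I\|A\|,\qquad M=|I|^{n-1}\int_I\|A^{(n)}\| .$$
Both quantities are unchanged by affine changes of time. A *continuous eigenvalue* is a continuous function $\lambda$ on $I$ with $\det(\lambda(t)-A(t))=0$.

**Problem definition.** We seek a bound of the form
$$\int_E|\lambda'|\le K\,(|E|/|I|)^{1/n}\qquad\text{for all measurable }E\subset I. \tag{1}$$
Taking $E=\{|\lambda'|>s\}$ in (1) gives the endpoint estimate
$$\sup_{s>0}\ s\,\big|\{|\lambda'|>s\}\big|^{(n-1)/n}\le K|I|^{-1/n}. \tag{2}$$

### 2.2 Assignment and sorted coordinates

The optimal assignment distance between two spectra, counted with multiplicity, is
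$$d(X,Y)=\min_{\pi\in S_n}\max_i|\lambda_i(X)-\lambda_{\pi(i)}(Y)| .$$
It agrees with the Euclidean assignment cost up to a factor $\sqrt n$.

Let $r_1(X)\le\dots\le r_n(X)$ be the real parts of the eigenvalues, and $r_{n+1}(X)\le\dots\le r_{2n}(X)$ their imaginary parts. Sorting solves the assignment problem on a line, so
$$|r_k(X)-r_k(Y)|\le d(X,Y). \tag{3}$$
For a path $X(t)$ whose sorted coordinates are absolutely continuous, define
$$V_X(E)=\sum_{k=1}^{2n}\int_E\Big|\frac{\mathrm d}{\mathrm dt}\,r_k(X(t))\Big|\,\mathrm dt .$$

## 3 SALSA: Spectra Aligned with Local Semi-Algebraic models

### 3.1 Optimal alignment

The first step relates assignment, sorted coordinates and individual eigenvalues.

**Lemma 1.** *Let $X(t)$ be continuous on $[a,b]$.*

*(i) If every eigenvalue of every $X(t)$ lies within $\rho$ of the spectrum of $X(a)$, then $d(X(a),X(b))\le2n\rho$.*

*(ii) Both $d(X(a),X(b))$ and $|\lambda(b)-\lambda(a)|$, for any continuous eigenvalue $\lambda$, are at most $\sum_k\operatorname{osc}_{[a,b]}r_k(X)$.*

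By part (ii), it suffices to bound $V_A$. Unlike eigenvalue branches, the sorted coordinates of two different paths can be subtracted.

### 3.2 Local algebraic models

We model the path by its Taylor polynomials of degree $n-1$. Such models have few changes of direction.

**Lemma 2.** *Let $X(t),Y(t)$ be matrix polynomials of degree less than $n$, and let $s\in\mathbb R$. The function $r_k(X(t))-r_k(Y(t))-st$ is locally absolutely continuous, and $\mathbb R$ splits into at most $n^C$ intervals on each of which it is monotone. Absolute continuity holds for polynomials of any degree.*

When the eigenvalues of a model do not all meet, it satisfies (1) with the better exponent $\alpha$. Moreover, the constant is its own oscillation in the assignment distance.

**Lemma 3.** *Let $X(t)$ be a matrix polynomial of degree less than $n$, and put $\omega=\max_{t,t'\in I}d(X(t),X(t'))$. Suppose that the spectrum of $X(t)$ has diameter at least $\delta>0$ throughout $I$, and that $\omega\le50\sqrt n\,\delta$. Then*
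$$V_X(E)\lesssim\omega\,(|E|/|I|)^\alpha\qquad(E\subset I).$$

Now let $B(t)$ be a matrix polynomial of arbitrary degree on $[0,1]$, with trace zero and $\|B\|\le2$. Write $\sigma(t)$ for its spectral radius, and put
$$\varepsilon(J)=|J|^{n-1}\int_J\|B^{(n)}\| .$$
We call a closed interval $J$ *regular at level* $\ell>0$ if
$$\frac{\ell}{2\sqrt n}\le\sigma\le5\ell\ \text{ on }J,\qquad \varepsilon(J)\le\Big(\frac{\ell}{80n^2}\Big)^n. \tag{4}$$

**Proposition 1.** *If $J$ is regular at level $\ell$, then $V_B(E)\lesssim\ell\,(|E|/|J|)^\beta$ for all measurable $E\subset J$.*

This estimate replaces induction on the degree. It treats all partial collisions at once, and its exponent exceeds $1/n$.

### 3.3 Restarting near total collisions

To cover the path by regular intervals, we restart whenever the size of the spectrum changes or the model error becomes too large. The cost of restarting is controlled by a scalar estimate.

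**Lemma 4.** *Let $f$ be a real polynomial with $|f'|\le N$ on $[0,1]$ and $\int_0^1|f^{(n)}|\le N$. Then*
$$\int_E\big|(|f|^{1/n})'\big|\le4nN^{1/n}|E|^{1/n}\qquad(E\subset[0,1]).$$

**Proposition 2.** *Let $A$ be a matrix polynomial on $[0,1]$ with $R\le1$ and $M\le1$, and let $B=A-\frac{\operatorname{tr}A}{n}\mathrm{Id}$. Then $\|A'\|\le6n^2$, and one of the following holds.*

*(a) The interval $[0,1]$ is regular at some level $\ell\le2\sqrt n$.*

*(b) Each $t$ with $\sigma(t)>0$ lies in the interior, relative to $[0,1]$, of an interval $J_t$ that is regular at a level $\ell_t$. For every finite disjoint subfamily,*
$$\sum\ell_t\lesssim\Big(\sum|J_t|\Big)^{1/n}. \tag{5}$$

**Summary.** Proposition 1 bounds the motion between restarts, and Proposition 2 bounds the total size of the restarts. The gap between $\beta$ and $1/n$ lets us combine them without losing the endpoint.

## 4 Theoretical analysis

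### 4.1 Matrix paths

**Theorem 1.** *There is an absolute constant $C$ with the following property. If $A\in W^{n,1}(I)$, then its sorted coordinates and all its continuous eigenvalues $\lambda$ are absolutely continuous, and for every measurable $E\subset I$,*
$$\int_E|\lambda'|\le V_A(E)\le K\Big(\frac{|E|}{|I|}\Big)^{1/n},\qquad K=n^C\,R^{1-1/n}(R+M)^{1/n}.$$
*In particular, (2) holds.*

The proof is in Appendix A.5. No assumption is made on normality, diagonalisability or the number of collisions.

**Corollary 1.** *Sample $A$ at times $t_0<\dots<t_m$ in $I$. Let $v_j\in\mathbb C^n$ be the difference of the spectra at $t_j$ and $t_{j-1}$ after alignment by optimal Euclidean assignment. For every set $S$ of steps,*
$$\sum_{j\in S}\|v_j\|_2\le\sqrt n\,K\Big(\frac1{|I|}\sum_{j\in S}(t_j-t_{j-1})\Big)^{1/n}.$$
*On a uniform grid, the $k$-th largest of the $\|v_j\|_2$ is at most $\sqrt n\,K\,m^{-1/n}k^{-(n-1)/n}$.*

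Thus any collection of steps obeys the same bound as a single step of the same total duration.

### 4.2 Polynomials

**Theorem 2.** *Let $a_1,\dots,a_n\in W^{n,1}(I)$ be complex-valued, and put*
$$\varrho=\max_j\max_I|a_j|^{1/j},\qquad M_j=|I|^{n-1}\int_I|a_j^{(n)}| .$$
*Every continuous root $\lambda$ of $z^n+a_1(t)z^{n-1}+\dots+a_n(t)$ is absolutely continuous, and satisfies (1) and (2) with*
$$K=n^C\Big(\varrho+\max_j\varrho^{1-j/n}M_j^{1/n}\Big).$$

The bound is invariant under affine changes of time, and both sides scale in the same way under $\lambda\mapsto c\lambda$, $a_j\mapsto c^ja_j$. Theorem 2 therefore answers both questions of [10]. It also recovers the $L^q$ bounds proved there.

## 5 Examples

**Integrability.** The companion matrix of $z^n-t$ on $[0,1]$ has $R=1$ and $M=0$. The eigenvalue $\lambda=t^{1/n}$ satisfies $\int_0^x|\lambda'|=x^{1/n}$ for every $x$. Hence the dependence on $|E|$ is optimal, and $\lambda'\notin L^{n/(n-1)}$.

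**Smoothness.** As in [8], fewer derivatives do not suffice. Fix $0<\gamma<1$ and a nonzero smooth bump $\varphi\ge0$ supported in $(0,1)$. Take disjoint intervals $[t_k,t_k+h_k]$ with $h_k=c/(k\log^2(k+1))$, and set
$$a(t)=\sum_kh_k^{n-1+\gamma}\varphi\big((t-t_k)/h_k\big).$$
Then $a\in C^{n-1,\gamma}$. The root $a^{1/n}$ of $z^n-a$ has infinite variation, because $\sum_kh_k^{(n-1+\gamma)/n}=\infty$.

**Dependence on $M$.** The companion matrix of $z^n-e^{iut}$ on $[0,1]$, with $u>0$, has $R=1$ and $M=u^n$. Each eigenvalue travels a distance $M^{1/n}/n$, so the power of $M$ is optimal.

**Dependence on $n$.** Let $A=T_{n-1}(t)\,\mathrm{Id}$ on $[-1,1]$, where $T_{n-1}$ is the Chebyshev polynomial. Then $R=1$, $M=0$, and the eigenvalue travels a distance $2(n-1)$. The constant therefore grows at least linearly.

## 6 Conclusion

The classical $1/n$-Hölder bound for spectra extends from intervals to arbitrary sets of times, provided that the $n$-th derivative is integrable. This gives the endpoint regularity of eigenvalues and roots, in scale-invariant form and with a polynomial constant.

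**Limitations.** We have not optimised the exponent $C$, and our argument gives a large value. The results concern smooth deterministic paths. They do not directly give false-alarm guarantees for the noisy recursive estimates of [1].

## Appendix A Proofs of main results

### A.1 Auxiliary results

We use four standard facts.

- **Enumeration.** The eigenvalues of a continuous matrix path on an interval can be listed, with multiplicity, by $n$ continuous functions [13, Chapter II, Theorem 5.2].
- **Markov's inequality.** A polynomial $p$ of degree at most $D$, with values in a normed space, satisfies $\max_I\|p'\|\le2D^2|I|^{-1}\max_I\|p\|$.
- **Bézout's theorem.** Coprime polynomials in two variables, of degrees $d_1$ and $d_2$, have at most $d_1d_2$ common zeros.
- **Covering.** If a compact set is covered by the relative interiors of closed subintervals of $[0,1]$, then it is covered by two finite subfamilies, each consisting of disjoint intervals. Indeed, order a minimal finite subcover and take alternate members.

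### A.2 Alignment and algebraic models

**Proof of Lemma 1.** Choose a continuous enumeration $\lambda_1,\dots,\lambda_n$.

For (i), the curve $\lambda_i([a,b])$ lies in $n$ discs of radius $\rho$. Project it onto a line through its endpoints. The segment between them is covered by $n$ intervals of length $2\rho$, so $|\lambda_i(b)-\lambda_i(a)|\le2n\rho$.

For (ii), the interval $\operatorname{Re}\lambda([a,b])$ is contained in the union of the ranges of $r_1,\dots,r_n$. Its length is at most the sum of their oscillations. The same holds for the imaginary part. Applying this to each $\lambda_i$ bounds $d$. ∎

**Proof of Lemma 2.** Multiplying $X$ and $Y$ by $-i$ if necessary, assume $k\le n$. Call the function $g$; it is continuous by (3).

The real parts of the eigenvalues of $X$ are eigenvalues of $H_X=\frac12(X\otimes\mathrm{Id}+\mathrm{Id}\otimes\overline X)$, which is polynomial in real $t$. Hence $g(t)$ is an eigenvalue of
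$$L(t)=H_X\otimes\mathrm{Id}-\mathrm{Id}\otimes H_Y-st\,\mathrm{Id}.$$
The polynomial $F(t,x)=\det(x-L(t))$ is monic in $x$ and has total degree at most $n^5$. Let $F_i$ be its distinct irreducible factors. Each depends on $x$.

Remove the $t$-coordinates of the common zeros of the following pairs:

- $F_i$ and $F_j$, for $i\ne j$;
- $F_i$ and $\partial_xF_i$;
- $F_i$ and $\partial_tF_i$, when $\partial_tF_i\not\equiv0$.

By Bézout's theorem, at most $2n^{10}$ points are removed. On each remaining interval the graph of $g$ follows a single $F_i$, and $g$ is smooth with $g'=-\partial_tF_i/\partial_xF_i$. This derivative either vanishes identically or never vanishes, so $g$ is monotone there.

A continuous function that is smooth and monotone between finitely many points is locally absolutely continuous. For higher degrees only the number of removed points changes. ∎

**Proof of Lemma 3.** We may assume $\omega>0$. Fix $t_0\in I$, let $\zeta_1,\dots,\zeta_n$ be the eigenvalues of $X(t_0)$, and put $T(t,z)=\det(z-X(t))$. Aligning the spectra at $t$ and $t_0$ gives
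$$|T(t,z)|\le\prod_i(|z-\zeta_i|+\omega)\qquad(t\in I,\ z\in\mathbb C).$$
The degree of $T$ in $t$ is at most $n^2$. If $z$ is an eigenvalue of $X(t)$, then $T(t,z)=0$, so Markov's inequality yields
$$\prod_i\frac{|z-\zeta_i|}{|z-\zeta_i|+\omega}\le\frac{2n^4|t-t_0|}{|I|}.$$
Let $\rho=\min_i|z-\zeta_i|\le\omega$. Every factor is at least $\rho/(2\omega)$. Some $\zeta_i$ is at distance at least $\delta/2$ from $z$, and its factor is at least $\delta/(\delta+2\omega)$. Therefore
$$\rho\lesssim\omega\,(|t-t_0|/|I|)^\alpha .$$
By Lemma 1(i) and (3), each $r=r_k(X)$ satisfies $|r(t)-r(t')|\le H(|t-t'|/|I|)^\alpha$ on $I$, with $H\lesssim\omega$.

Let $x=|E|/|I|>0$ and $s=Hx^\alpha/|E|$. On a subinterval of length $y|I|$, the function $r(t)-st$ increases by at most
$$H(y^\alpha-x^{\alpha-1}y)\le Hx^\alpha .$$
Lemma 2 with $Y=0$ then gives $\int_I(r'-s)_+\lesssim Hx^\alpha$. Hence
$$\int_E(r')_+\le s|E|+\int_I(r'-s)_+\lesssim Hx^\alpha .$$
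The negative part is treated in the same way. Summing over $k$ completes the proof. ∎

### A.3 Regular intervals

**Proof of Proposition 1.** Rescale time so that $|J|=1$. This does not change $\varepsilon$. Note that (4) and $\sigma\le2$ imply $\varepsilon(J)\le1$.

*Step 1: aligning the path with its models.* For an interval $I\subset J$, let $B_I$ be the Taylor polynomial of degree $n-1$ at the left endpoint of $I$. Then $\|B-B_I\|\le\varepsilon(I)$ on $I$.

Fix $t\in I$ and $u\in[0,1]$, and let $z$ be an eigenvalue of $(1-u)B(t)+uB_I(t)$. Then $|z|\le3$. The smallest singular value of $z-B(t)$ is at most $\varepsilon(I)$, and the others are at most $5$. Thus
$$|\det(z-B(t))|\le5^{n-1}\varepsilon(I).$$
Since $B(t)$ has trace zero, its spectrum has diameter at least $\sigma(t)$. So one of its eigenvalues lies at distance at least $\sigma(t)/2\ge\ell/(4\sqrt n)$ from $z$. It follows that $z$ is within $5(4\sqrt n\,\varepsilon(I)/\ell)^\alpha$ of the spectrum of $B(t)$. Lemma 1(i), applied in the variable $u$, gives
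$$d(B(t),B_I(t))\le e(I):=10n\Big(\frac{4\sqrt n}{\ell}\Big)^\alpha|I|\Big(\int_I\|B^{(n)}\|\Big)^\alpha. \tag{6}$$
By (4),
$$e(I)\le|I|\,e(J)\le\frac{\ell|I|}{8n}.$$
Consequently, on $I$ the spectrum of $B_I$ has diameter at least $\ell/(4\sqrt n)$ and modulus at most $6\ell$. Lemma 3 therefore applies to $B_I$. Its oscillation $\omega_I$ satisfies, by Lemma 1(ii),
$$\omega_I\le\min\{12\ell,\ V_B(I)+2e(I)\}. \tag{7}$$

*Step 2: comparing velocities.* We claim that, for each $k$,
$$\int_I\big|\big(r_k(B)-r_k(B_I)\big)'\big|\lesssim e(I). \tag{8}$$
Let $\mathcal D_m$ be the partition of $I$ into $2^m$ equal intervals. Define $g_m=r_k(B_Q)$ on each $Q\in\mathcal D_m$, using half-open intervals except for the last.

By (3) and (6), $|g_{m+1}-g_m|\le2e(Q)$ on $Q\in\mathcal D_m$. Apply Lemma 2 on the two halves of $Q$, and include the jumps at their endpoints. The total variation of $g_{m+1}-g_m$ on $I$ is then
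$$\lesssim\sum_{Q\in\mathcal D_m}e(Q)\le2^{-m\alpha}e(I),$$
where the last step uses concavity of $x^\alpha$. Now $\sum_m2^{-m\alpha}\lesssim1$, and $g_m\to r_k(B)$ uniformly. Lower semicontinuity of total variation proves (8).

Combining (8) with Lemma 3 gives
$$V_B(E)\lesssim\omega_I\,(|E|/|I|)^\alpha+e(I)\qquad(E\subset I). \tag{9}$$

*Step 3: a recursive inequality.* Define
$$\Phi(x)=\ell^{-1}\sup\{V_B(E):E\subset J,\ |E|\le x\}.$$
This is $\ell^{-1}$ times the integral of the decreasing rearrangement of the density of $V_B$. Hence $\Phi(x)/x$ is nonincreasing. By (7) and (9), $\Phi(1)\lesssim1$.

Fix $0<x\le y\le1$ and put $s=\ell\,\Phi(y)/y\ge V_B(J)$. Let $\Omega$ be the union of the maximal dyadic intervals $I\subset J$ with $V_B(I)>s|I|$. These have three properties.

- Each satisfies $V_B(I)\le2s|I|$, by maximality.
- Outside $\Omega$, the density of $V_B$ is at most $s$ almost everywhere.
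- We have $|\Omega|\le y$. Indeed, if $\Omega$ is nonempty, then $\Phi(|\Omega|)/|\Omega|>\Phi(y)/y$.

Let $|E|\le x$. By (7), (9) and Hölder's inequality,
$$V_B(E)\lesssim sx+\sum_I\big(s|I|^{1-\alpha}|E\cap I|^\alpha+\ell|I|\big)\lesssim s\,y^{1-\alpha}x^\alpha+\ell y .$$
Thus there is a number $P=n^C\ge1$ such that
$$\Phi(1)\le P,\qquad \Phi(x)\le P\big[(x/y)^\alpha\Phi(y)+y\big]\quad(0<x\le y\le1). \tag{10}$$

*Step 4: iteration.* Put
$$\theta=(2P)^{-(n-1)(2n-1)},\qquad y_0=\theta^{\beta/(1-\beta)},\qquad D=(2P)^5 .$$
Since $\alpha-\beta=1/((n-1)(2n-1))$, these choices give
$$P\theta^\alpha=\tfrac12\theta^\beta,\qquad y_0^\beta=(2P)^{-4(n-1)/(2n-3)}\ge(2P)^{-4},\qquad y\le(\theta y)^\beta\ \text{ for }y\le y_0 .$$
For $x\ge y_0$ we have $\Phi(x)\le P\le Dx^\beta$.

If $y\le y_0$ and $\Phi(y)\le Dy^\beta$, then (10) gives
$$\Phi(\theta y)\le(D/2+P)(\theta y)^\beta\le D(\theta y)^\beta .$$
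So $\Phi(y)\le Dy^\beta$ at every $y=\theta^ky_0$. For $\theta y\le x\le y$ with such a $y$, one more application of (10) gives $\Phi(x)\le(PD+P)x^\beta$. As $PD+P\lesssim1$, the proposition follows. ∎

### A.4 Restarting

**Proof of Lemma 4.** Assume that $f$ is not constant. Cut $[0,1]$ at every $(n-1)$-th distinct zero of $f'$ in $(0,1)$. This produces closed blocks $U$; put $\Lambda_U=\max_U|f'|$.

Each block except possibly the last contains at least $n-1$ zeros of $f'$. By Rolle's theorem, each of $f',\dots,f^{(n-1)}$ vanishes somewhere in such a block. Successive integration gives
$$\Lambda_U\le|U|^{n-2}\int_U|f^{(n)}| .$$
For the last block we use $\Lambda_U\le N$. Hölder's inequality now yields $\sum_U\Lambda_U^\alpha\le2N^\alpha$.

Each block splits into at most $2n$ intervals on which $|f|$ is monotone. On one of these, $|f|$ maps the points of $E$ to a set $S$ of measure at most $\Lambda_U|E\cap U|$. Its contribution to the integral is
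$$\int_S\tfrac1n\,y^{1/n-1}\,\mathrm dy\le|S|^{1/n}.$$
The total is therefore at most
$$2n\sum_U(\Lambda_U|E\cap U|)^{1/n}\le2n\Big(\sum_U\Lambda_U^\alpha\Big)^{(n-1)/n}|E|^{1/n}\le4nN^{1/n}|E|^{1/n}.\qquad∎$$

**Proof of Proposition 2.** Let $A_0$ be the Taylor polynomial of $A$ at $0$, of degree $n-1$. Since $M\le1$, the derivatives of $A-A_0$ of orders $0,\dots,n-1$ have norm at most $1$. In particular $\|A_0\|\le2$. Markov's inequality gives
$$\|A^{(k)}\|\le3(2n^2)^k,\qquad\|B^{(k)}\|\le6(2n^2)^k\qquad(0\le k<n).$$
Also $\|B\|\le2$ and $\int_0^1\|B^{(n)}\|\le2$.

For $2\le j\le n$, let $f_j=\operatorname{tr}B^j$. The $n$-th derivative of $B^j$ is a sum of $j^n$ products, each with at most one factor of order $n$. Hence the real and imaginary parts of $f_j$ satisfy the hypotheses of Lemma 4 with $N=(24n^4)^n$. Define
$$\tau=\max_{2\le j\le n}\max\big\{|\operatorname{Re}f_j|^{1/j},\ |\operatorname{Im}f_j|^{1/j}\big\}.$$
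Write $|f|^{1/j}=(|f|^{1/n})^{n/j}$ and use $|f_j|\le n2^j$. Lemma 4 and the chain rule show that $\tau$ is absolutely continuous and
$$\int_E|\tau'|\lesssim|E|^{1/n}. \tag{11}$$

The function $\tau$ is comparable to $\sigma$. Clearly $\tau\le\sqrt n\,\sigma$. Conversely, put $m=\max_j|f_j|^{1/j}\le2^{1/4}\tau$. Since $\operatorname{tr}B=0$, Newton's identities bound the $j$-th characteristic coefficient of $B$ by $m^j$. Every eigenvalue therefore has modulus at most $2m$, so $\sigma\le3\tau$.

The restart statistic is
$$\nu(J)=\int_J|\tau'|+80n^2\,\varepsilon(J)^{1/n}.$$
If $t\in J$, $\tau(t)>0$ and $\nu(J)\le\tau(t)/2$, then $\tau(t)/2\le\tau\le3\tau(t)/2$ on $J$. So $J$ is regular at level $\tau(t)\le2\sqrt n$. If this occurs with $J=[0,1]$, we obtain (a).

Otherwise, for each $t$ with $\sigma(t)>0$, continuity provides $h>0$ such that $J_t=[t-h,t+h]\cap[0,1]$ satisfies $\nu(J_t)=\tau(t)/2$. Put $\ell_t=\tau(t)$. For a finite disjoint subfamily with union $W$, (11) and Hölder's inequality give
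$$\sum\ell_t=2\sum\nu(J_t)\lesssim|W|^{1/n}+|W|^{(n-1)/n}\lesssim|W|^{1/n}.$$
This is (5). ∎

### A.5 Main theorems

**Proof of Theorem 1.** The case $R=0$ is trivial. Rescale so that $I=[0,1]$.

*Step 1: polynomial paths with $R\le1$ and $M\le1$.* We show that $V_A(E)\lesssim|E|^{1/n}$. Passing from $A$ to its traceless part $B$ translates the spectrum at speed at most $6n^2$. It therefore suffices to bound $V_B$.

In case (a) of Proposition 2, the bound follows from Proposition 1. Consider case (b). The set $\{\sigma=0\}$ is the common zero set of the polynomials $f_j$. It is either finite or all of $[0,1]$, and in the latter case $V_B=0$. By inner regularity, we may assume that $E$ is a compact subset of $\{\sigma>0\}$.

Cover $E$ by two finite disjoint families of the intervals $J_t$. Within one family, group the intervals according to
$$2^{-k-1}<\frac{|E\cap J_t|}{|J_t|}\le2^{-k},\qquad k=0,1,2,\dots$$
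The intervals in group $k$ have total length at most $2^{k+1}|E|$. Proposition 1 and (5) give
$$V_B(E)\lesssim\sum_{k\ge0}2^{-k\beta}\big(2^{k+1}|E|\big)^{1/n}\lesssim|E|^{1/n},$$
because $\beta-1/n=1/(n(2n-1))$.

*Step 2: arbitrary polynomial paths.* Normalise $R=1$, and suppose that $M>1$. Put $\mu(U)=\int_U\|A^{(n)}\|$. Every point of $[0,1]$ lies in the relative interior of an interval $U$ with $|U|^{n-1}\mu(U)=1$. Cover $[0,1]$ by two finite disjoint families of such intervals. Within each family, Hölder's inequality gives
$$\sum_U|U|^{-\alpha}=\sum_U|U|^{1-\alpha}\mu(U)^\alpha\le M^\alpha .$$
Apply Step 1 to each $U$ after rescaling time. Then
$$V_A(E)\lesssim\sum_U\Big(\frac{|E\cap U|}{|U|}\Big)^{1/n}\lesssim M^{1/n}|E|^{1/n}.$$
Undoing the normalisation proves the bound on $V_A$ for polynomial paths.

*Step 3: general paths.* Approximate $A$ by matrix polynomials in $W^{n,1}$. The quantities $R$ and $M$ converge, and the sorted coordinates converge uniformly. For finitely many non-overlapping intervals $[a_i,b_i]$, we obtain in the limit
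$$\sum_i\sum_k\big|r_k(A(b_i))-r_k(A(a_i))\big|\le K\Big(\sum_i(b_i-a_i)\Big)^{1/n}.$$
This proves absolute continuity of the sorted coordinates. Refining the intervals gives the bound on $V_A(E)$ for finite unions of intervals, and approximation extends it to all measurable $E$.

Finally, Lemma 1(ii) gives $|\lambda(b)-\lambda(a)|\le V_A([a,b])$ for every continuous eigenvalue. Hence $\lambda$ is absolutely continuous and $\int_E|\lambda'|\le V_A(E)$. ∎

**Proof of Corollary 1.** Lemma 1(ii) gives
$$\|v_j\|_2\le\sqrt n\,d(A(t_{j-1}),A(t_j))\le\sqrt n\,V_A([t_{j-1},t_j]).$$
Apply Theorem 1 to the union of the selected steps. For the last assertion, select the $k$ largest. ∎

**Proof of Theorem 2.** The case $\varrho=0$ is trivial. Otherwise, $\lambda/\varrho$ is a continuous eigenvalue of the companion matrix with coefficients $a_j/\varrho^j$. For this matrix,
$$R\le1+\sqrt n,\qquad M\le\sum_jM_j/\varrho^j .$$
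Apply Theorem 1 and multiply by $\varrho$. ∎
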